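\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\muhom}{\mu hom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\begin{abstract}
Lisi found an orbit homoclinic to a hyperbolic rest point on an energy level of restricted contact type, under a displaceability hypothesis. We remove this hypothesis in the cotangent bundle of every closed manifold. The rest point may also be replaced by a whiskered invariant manifold of zero action, such as a torus. No convexity, smallness or genericity is assumed.

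We also treat the companion problem, Arnold's chord conjecture. We prove it, for all contact forms, for every Legendrian sphere in the cosphere bundle of a closed manifold that is simply connected or covered by Euclidean space. Over a negatively curved base we prove it for every Legendrian whose fundamental group has quasiconvex image of infinite index, and in particular for all Legendrian tori.

In both problems, the absence of the desired orbit produces two sheaves, one from the forward flow and one from the backward flow. Pairing them at infinite action gives a contradiction.
\end{abstract}

\title{Homoclinic orbits and Reeb chords in cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the existence of homoclinic orbits and of Reeb chords on energy levels that need not be displaceable. Global existence theorems for orbits homoclinic to a rest point in $\R^{2n}$ were obtained variationally by Coti-Zelati, Ekeland and S\'er\'e \cite{CZES}, by Hofer and Wysocki \cite{HW} and by S\'er\'e \cite{Sere}. Lisi \cite{Lisi} recognized the problem as a relative of Arnold's chord conjecture. Following Mohnke \cite{Mohnke}, he thickened the unstable manifold to a closed Lagrangian and applied Chekanov's energy--capacity inequality \cite{Chekanov}. That argument needs a Hamiltonian displacement. We show that in a cotangent bundle the topology of the base can be used instead.

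Throughout, $Q$ is a closed connected manifold of dimension $n$, and $\omega = d(p\,dq)$ is the canonical form on $T^*Q$. The vector field of a smooth Hamiltonian $H$ is given by $i_{X_H}\omega=-dH$, and its flow is denoted $\phi_t$. An orbit is \textit{homoclinic} to a compact invariant set $Z$ if it lies outside $Z$ and approaches $Z$ as $t\to\pm\infty$.

Let $Z\subset H^{-1}(0)$ be a closed connected invariant submanifold of dimension less than $n$. We call $Z$ \textit{whiskered} if there are compact Lagrangian submanifolds $D^u,D^s\subset H^{-1}(0)$ with the following properties. Each is a disc bundle with zero section $Z$, and they meet cleanly, exactly along $Z$. The field $X_H$ points out of $D^u$ and into $D^s$ along their boundaries. Backward orbits in $D^u$ and forward orbits in $D^s$ approach $Z$. Hyperbolic rest points, hyperbolic periodic orbits and invariant tori with smooth Lagrangian whiskers are examples.

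The cosphere bundle $S^*Q$ carries its standard contact structure. A \textit{chord} of a Legendrian $\Lambda$, for a given contact form, is a Reeb trajectory of positive length with both ends on $\Lambda$. Arnold's conjecture \cite{Arnold} asks for a chord for every closed Legendrian and every contact form.

Our results are the following.

\begin{theorem}\label{T:Homoclinic}
Let $\lambda$ be any primitive of $\omega$ on $T^*Q$. Let $H$ be defined on an open subset of $T^*Q$, with $\Sigma=H^{-1}(0)$ compact, and let $Z\subset\Sigma$ be whiskered. Suppose that $\lambda|_{TZ}=0$ and that
\[
\lambda(X_H)>0\quad\text{on }\Sigma\setminus Z .
\]
Then $X_H$ has an orbit homoclinic to $Z$.
\end{theorem}

\begin{theorem}\label{T:Chords}
Let $n\ge3$, let $\Lambda\subset S^*Q$ be a closed connected Legendrian, and let $\Pi$ be the image of $\pi_1(\Lambda)$ in $\pi_1(Q)$. Assume one of the following:
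\begin{enumerate}
\item[(a)] $\pi_1(Q)$ is finite and $\Lambda$ is a sphere;
\item[(b)] the universal cover of $Q$ is homeomorphic to $\R^n$, and $\Pi$ is trivial;
\item[(c)] $Q$ admits a metric of negative sectional curvature, and $\Pi$ is quasiconvex of infinite index.
\end{enumerate}
Then $\Lambda$ has a chord for every contact form.
\end{theorem}

When $Z$ is a point, Theorem \ref{T:Homoclinic} is the autonomous theorem of \cite{Lisi}, in $T^*Q$, with the displaceability hypothesis deleted. It contains S\'er\'e's theorem, since every ball of $\R^{2n}$ embeds in $T^*T^n$. Orbits homoclinic to tori and to more general invariant sets were known near integrable systems \cite{Eliasson}, and for fibrewise convex Hamiltonians \cite{Bolotin,Fathi,CP}. The condition on $\lambda(X_H)$ plays the role that action minimization plays in the convex theory. Time-periodic superquadratic systems on $T^*Q$ were treated by Cieliebak and S\'er\'e \cite{CS}.

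The chord conjecture for $n=2$ is a case of the theorem of Hutchings and Taubes \cite{HT}. In higher dimensional cosphere bundles, Bro\'ci\'c, Cant and Shelukhin \cite{BCS} proved it for Legendrians isotopic to conormals. Further cases, under conditions on the base or on the Legendrian, are due to Zhou \cite{Zhou}, Guo and Zhou \cite{GZ}, and Bro\'ci\'c and Cant \cite{BC}; see also \cite{Shelukhin}. Bro\'ci\'c and Cant single out negatively curved bases as seemingly beyond their method. Theorem \ref{T:Chords} makes no assumption on the Legendrian isotopy class or on fillings. Case (c) includes every $\Lambda$ whose fundamental group contains no non-abelian free subgroup, since $\Pi$ is then cyclic. We do not obtain chords for all Legendrians in $S^*Q$, nor do we remove displaceability in an arbitrary exact symplectic manifold.

For an example to which Theorem \ref{T:Homoclinic} applies, take
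\[
H(q,p)=\langle p,v(q)\rangle+N(q,p)-V(q).
\]
Here $V\ge0$ vanishes exactly on a submanifold $Z$ to which the vector field $v$ is tangent. The function $N$ is superlinear, vanishes to second order at $p=0$, and satisfies $p\cdot\partial_pN>N$ for $p\neq0$. It need not be convex. On $H^{-1}(0)$ we have $p\,dq(X_H)=p\cdot\partial_pN-N+V$, which is positive off $Z$. So $Z$ has a homoclinic orbit whenever it is whiskered.

Another family of examples comes from Weinstein structures. The corresponding corollary in \cite{Lisi} requires all lower critical points to have index less than $n$. On a cotangent bundle their indices may be arbitrary.

\begin{corollary}\label{C:Weinstein}
Let $Y$ be a Liouville vector field on $T^*Q$ that is gradient-like for an exhausting Morse function $F$. If $x_0$ is the only critical point on its level, and is a hyperbolic zero of $X_F$, then $X_F$ has an orbit homoclinic to $x_0$.
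\end{corollary}

We outline the proofs. As in \cite{Lisi}, if there is no homoclinic orbit then the action is proper on both whiskers, and Mohnke's thickening closes them up at any height. We use the thickening to attach to each whisker a sheaf, in the sense of Tamarkin and Guillermou \cite{Tamarkin,Guillermou}. The action is bounded below on one whisker and above on the other. Because of this, the pairing of the two sheaves can be followed from action $-\infty$ to $+\infty$. It exhibits the homology of the homotopy fibre of $Z\to Q$ as a tensor product, on which every cap product acts through either factor. All cap products are then scalars, which forces $\dim Z=n$. This use of local systems is modelled on the proofs that nearby Lagrangians are homotopy equivalent to the zero section \cite{Abouzaid,Guillermou}. Compare also the work of Lazarev and Sylvan \cite{LS} on Lagrangian discs.

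A Legendrian without chords carries a sheaf that is killed by infinite wrapping, in the sense of Kuo \cite{Kuo}. Such a sheaf cannot have both compact support and finite rank. Hu, Shende and Wang \cite{HSW} use a related mechanism. In cases (b) and (c) we force compact support by pairing with a distant deck translate. In case (a) we force finite rank by twisting the coefficients so that no local system survives. Twistings of this kind appear in Floer theory in \cite{AFO,BDHO}.

Section \ref{S:Homoclinic} proves Theorem \ref{T:Homoclinic} and introduces the tools. Section \ref{S:Legendrian} proves Theorem \ref{T:Chords}.

\section{The homoclinic case}\label{S:Homoclinic}

We work with unbounded complexes of sheaves over $K=\F_2[z^{\pm1}]$, where $z$ has degree one. All functors, including $\Hom$ and $\Gamma$, are derived. Every $K$-module is free and all shifts are isomorphic, so we omit shifts and do linear algebra as over a field. The results of \cite{KS} that we quote hold over any commutative ring spectrum, see \cite{JT,NS}. A \textit{local system} is a locally constant complex, of any rank and with arbitrary higher monodromy.

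We regard the microsupport $\MS(\cF)$ of a sheaf on $M$ as a subset of $S^*M$ or as a cone, and we suppress the zero section. A sheaf is \textit{simple} along a Legendrian if its microstalks have rank one. We use two further results.

\smallskip
(I) \cite{GKS}. Let $\varphi_a$ be a contact isotopy of $S^*M$ with homogeneous Hamiltonian $h_a$. Every sheaf $\cF$ on $M$ extends uniquely and functorially to a sheaf on $M\times\R$, its \textit{movie}, with microsupport
\[
\{(\varphi_a\xi;\,a,\sigma) : \xi\in\MS(\cF),\ \sigma=-h_a(\varphi_a\xi)\}.
\]
The slices $T_a\cF$ define equivalences $T_a$. These preserve simplicity and commute with tensoring by local systems. They are microlocally the identity on an open set where all $h_a$ vanish.

\smallskip
(II) \cite[Parts 10 and 11]{Guillermou}, see also \cite{NS,KL}. Let $\Lambda\subset S^*M$ be a closed Legendrian and $\Lambda_u$ its image under a Reeb flow. There is a simple microsheaf along $\Lambda$, because the only obstruction over $\F_2$ is the Maslov class, which $z$ absorbs. For small $u\ne0$, any such microsheaf is represented along $\Lambda$ by a compactly supported sheaf $\cS$ with $\MS(\cS)\subset\Lambda\cup\Lambda_u$. Locally on $M$, this \textit{double} is the cone of the continuation map of a local representative. Morphisms between doubles are computed by $\muhom$ along $\Lambda$. A double tensored with a local system $\cL$ is again a double, so
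\begin{equation}\label{E:double}
\Hom(\cS,\cS\otimes\cL)\cong\Gamma(\Lambda;\cL).
\end{equation}

We identify $T^*Q\times\R$ with the part $\{\tau>0\}$ of $S^*(Q\times\R)$ by $p=-\xi/\tau$. On $Q\times\R$, the symbol $T_c$ denotes translation by $c$ in the last coordinate $t$.

\begin{proof}[Proof of Theorem \ref{T:Homoclinic}]
Assume that no orbit is homoclinic to $Z$. After translating the fibres by a closed one-form, we have $\lambda=p\,dq+dh$ for some function $h$.

We start with the whiskers. Flowing out $D^u$ and $D^s$ gives injective Lagrangian immersions $i_+:L_+\to\Sigma$ and $i_-:L_-\to\Sigma$, where $L_\pm$ deformation retracts onto $Z$. Their images meet only along $Z$. Since $\lambda|_{TZ}=0$, we have $i_\pm^*\lambda=dG_\pm$ with $G_\pm=0$ on $Z$. The derivative of $G_\pm$ along the flow is $\lambda(X_H)$, so $\pm G_\pm>0$ off $Z$.

Let $x\in\partial D^u$. If $\int_0^\infty\lambda(X_H)(\phi_tx)\,dt$ were finite, the integrand would tend to zero, being nonnegative and uniformly continuous. The orbit of $x$ would then be homoclinic. Hence $G_+(\phi_tx)$ increases to infinity, and by Dini's theorem it does so uniformly on $\partial D^u$. Thus $G_+$ is proper, and likewise $G_-$. The Legendrian lifts
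\[
\hat L_\pm=\{(i_\pm(x),\,G_\pm(x)-h(i_\pm(x)))\}\subset T^*Q\times\R
\]
are therefore properly embedded. For some constant $C$ they lie in $\{t\ge-C\}$ and $\{t\le C\}$ respectively. The set $\hat L_+\cap T_c\hat L_-$ is empty for $c\neq0$. For $c=0$ it is a clean intersection $\hat Z\cong Z$.

Next, let $Y$ be given by $i_Y\omega=\lambda$, with flow $\psi_s$. The functions $G_\pm$ are critical along $Z$, so there $\lambda$ vanishes on $TD^u+TD^s$. Hence $Y\in TD^u\cap TD^s=TZ$, and $Z$ is invariant under $\psi_s$. Fix $S>0$ such that $\psi_s(\Sigma)$ lies in the domain of $H$ for $|s|\le S$. On $\Sigma\setminus Z$ we have $dH(Y)=\lambda(X_H)>0$. So along a trajectory of $Y$ outside $Z$, the function $H$ has at most one zero. Consequently, for $s,s'\in[-S,0]$, $x\in\Sigma\setminus Z$ and $x'\in\Sigma$,
\begin{equation}\label{E:thick}
\psi_s(x)=\psi_{s'}(x')\quad\Longrightarrow\quad(s,x)=(s',x').
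\end{equation}

By Lemma \ref{L:quantize} below, there are simple sheaves $\cF_\pm$ on $Q\times\R$ with microsupport $\hat L_\pm$, supported in $\{\pm t\ge-C\}$. Let $f:Z\to Q$ be the projection. Near a point of $\hat Z$, a contact transformation takes the two Legendrians to the $1$-jets of the functions $0$ and $|y|^2$, where $y$ is a coordinate normal to $Z$. In this model the sheaves are $K_{\{t\ge0\}}$ and $K_{\{t\ge|y|^2\}}$, and their $\muhom$ is constant of rank one on $\{y=0\}$. So there is a rank one local system $\cN$ on $Z$ with
\[
\muhom(\cF_+,\cF_-\otimes\cM)\cong\cN\otimes f^*\cM
\]
for every local system $\cM$ on $Q$. Lemma \ref{L:quantize} allows us to twist $\cF_-$ by $\cN^{-1}$, so we may assume that $\cN$ is trivial.

Lemma \ref{L:pairing} now gives a local system $\cE=\cE(\cF_-)$ on $Q$, a point $q_0$, and isomorphisms
\begin{equation}\label{E:main}
\Gamma(Q;\cE\otimes\cM)\cong\Hom(\cF_+,\cF_-\otimes\cM)\cong\Gamma(Z;f^*\cM),
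\qquad \cE_{q_0}\cong U\otimes V.
\end{equation}
The first two are natural in $\cM$. The module $U$ depends only on $\cF_+$, and $V$ only on $\cF_-$.

Let $\cL$ be a local system on $Q$ and let $b$ be a class in $\Gamma(Z;f^*\cL)$. Lemma \ref{L:quantize} provides morphisms $b_\pm:\cF_\pm\to\cF_\pm\otimes\cL$ that are microlocally equal to $b$ near $\hat Z$. The two operations
\[
\varphi\mapsto(\varphi\otimes1)\circ b_+,\qquad\varphi\mapsto(b_-\otimes1)\circ\varphi
\]
are defined on the sheaf $\cH$ from which $\cE$ is built in Lemma \ref{L:pairing}. They therefore induce maps $\rho_+,\rho_-:\cE\to\cE\otimes\cL$ compatible with \eqref{E:main}. We compute these maps in two ways.

Microlocalization respects composition, and composition of $\muhom$ is $K$-bilinear and unital. So on $\Gamma(Z;f^*\cM)$ both operations are the cup product with $b$.

At $q_0$, the element $u\otimes v$ is a composite $v\circ u$. Precomposition affects only $u$, and postcomposition affects only $v$. So on the stalk
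\begin{equation}\label{E:factors}
\rho_+=B_+\otimes1,\qquad\rho_-=1\otimes B_-,
\end{equation}
for some $B_+:U\to U\otimes\cL_{q_0}$ and $B_-:V\to V\otimes\cL_{q_0}$.

It remains to choose the local systems. Let $\Phi$ be the homotopy fibre of $f$ over $q_0$. Let $\cA$ and $\cL$ be the local systems of chains and of cochains on the fibres of the path fibration based at $q_0$. Evaluation at the constant loop gives a morphism $e:\cL\otimes\cA\cong\cL_{q_0}\otimes\cA\to\cA$. We have $\Gamma(Z;f^*\cL)\cong C^*(\Phi;K)$. Poincar\'e duality on $Q$ and on $Z$, together with \eqref{E:main}, gives
\[
U\otimes V\cong\Gamma(Q;\cE\otimes\cA)\cong\Gamma(Z;f^*\cA)\cong C_*(\Phi;K)\neq0 .
\]

A class $\beta\in H^j(\Phi;\F_2)$ determines a class $b$ as above. The cup product with $b$, followed by $e$, is the cap product with $\beta$ on $C_*(\Phi;K)$. By \eqref{E:factors}, this operator on $U\otimes V$ has both the form $B\otimes1$ and the form $1\otimes B'$. It is therefore a scalar.

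For $j=0$, this says that $\Phi$ is connected. For $j>0$, the cap product kills the class of a point, so the scalar is zero and $\beta=0$. Hence $\Phi$ has the mod $2$ homology of a point, and $f$ is an isomorphism on mod $2$ homology. This is impossible, since $\dim Z<n$.
\end{proof}

The first lemma is where Mohnke's construction enters. We keep the notation of the proof above.

\begin{lemma}\label{L:quantize}
There are simple sheaves $\cF_\pm$ with $\MS(\cF_\pm)=\hat L_\pm$, supported in $\{\pm t\ge-C\}$, with the following property. For each local system $\cL$ on $Q$, every class in $\Gamma(Z;f^*\cL)$ is the microlocalization near $\hat Z$ of a morphism $\cF_\pm\to\cF_\pm\otimes\cL$. The microsheaf of $\cF_\pm$ near $\hat Z$ may be changed by any rank one local system on $Z$.
\end{lemma}

\begin{proof}
We treat $\cF_+$. For $\cF_-$, reverse the signs of the actions and translations.

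Put $r_0=e^{-S}$. Fix an embedded arc $\gamma$ in $[0,1]\times[r_0,1]$ from $(0,1)$ to $(0,r_0)$, horizontal near its ends. For large $A$, let $N_A\subset[r_0,1]\times L_+$ be the union of the two sheets $\{1,r_0\}\times\{G_+\le A\}$ with the set $\{(r,x):(G_+(x)-A,r)\in\gamma\}$. This is a closed manifold.

The map $(r,x)\mapsto\psi_{\log r}(i_+(x))$ pulls $\lambda$ back to $r\,dG_+$, and it restricts to an exact Lagrangian immersion of $N_A$. The primitive of $\lambda$ equals $G_+$ on the first sheet, $A+O(1)$ along the turn, and $r_0G_++(1-r_0)A+O(1)$ on the second sheet. By \eqref{E:thick}, double points occur only between the two copies of $Z$. Their action difference is $(1-r_0)A+O(1)$.

Let $\Lambda^A\subset T^*Q\times\R$ be the Legendrian lift, and set $u(A)=(1-r_0)A/2$. For $A\ge A_0$ with $A_0$ large, the link $\Lambda^A\cup T_u\Lambda^A$ is embedded for all $0<u\le u(A)$. Apply (II) to $\Lambda^{A_0}$ with a small $u>0$ to get a sheaf $\cS$. Now deform the link: first increase $u$ to $u(A_0)$, and then let $A\to\infty$ with $u=u(A)$.

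In the second stage, the part of the link below the height $u(A)-O(1)$ does not move, and it coincides with $\hat L_+$. So the deformation is generated by compactly supported contact Hamiltonians that vanish on a fixed neighbourhood of $\hat Z$, and whose supports escape to $t=+\infty$. By (I), the movie of $\cS$ is eventually constant over each set $\{t<c\}$. Let $\cF_+$ be its eventual value.

This sheaf is simple, has microsupport $\hat L_+$, and agrees microlocally with $\cS$ near $\hat Z$. It vanishes for very negative $t$, and hence for $t<-C$. Classes and local systems on $Z$ pull back along $N_{A_0}\to L_+\simeq Z$. The remaining assertions follow from \eqref{E:double}, the functoriality in (I), and the freedom in the initial choice of microsheaf.
\end{proof}

For $\cG=\cF_-\otimes\cM$, let $\tilde\cG$ be the sheaf on $Q\times\R_t\times\R_c$ with slices $T_c\cG$, and put $\cH=\sHom(\pr^*\cF_+,\tilde\cG)$. Push $\cH$ forward along $\R_t$, and denote by $\cE^c(\cG)$ the restriction of the result to $Q\times\{c\}$. For sheaves on $\R$ with microsupport in $\{\tau\ge0\}$, write $\Hom_\infty(\cX,\cX')=\colim_c\Hom(\cX,T_c\cX')$. Let $\one=K_{(-\infty,0)}$.

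\begin{lemma}\label{L:pairing}
The sheaves $\cE^c(\cG)$ form a direct system, and $\cE(\cG)=\colim_c\cE^c(\cG)$ is a local system. There are natural isomorphisms
\[
\Gamma(Q;\cE(\cG))\cong\Hom(\cF_+,\cG)\cong\Gamma(\hat Z;\muhom(\cF_+,\cG)),
\]
the second being microlocalization. For generic $q_0$, composition is an isomorphism $U\otimes V(\cG)\to\cE(\cG)_{q_0}$, where
\[
U=\Hom_\infty(\cF_+|_{q_0\times\R},\one),\qquad V(\cG)=\Hom_\infty(\one,\cG|_{q_0\times\R}).
\]
Finally, $\cE(\cF_-)\otimes\cM\cong\cE(\cF_-\otimes\cM)$.
\end{lemma}

\begin{proof}
The support of $\cH$ lies in $\{-C\le t\le C+c\}$. It is proper over $Q\times\R_c$, and empty over $c<-2C$. Every nonzero covector in $\MS(\tilde\cG)$ has nonzero $dc$-component $\sigma$, so \cite[Propositions 5.4.14 and 5.4.4]{KS} apply. They show that the pushforward of $\cH$ to $Q\times\R_c$ has only covectors of the form
\begin{equation}\label{E:difference}
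(\xi,\sigma)=\tau\,(p_+-p_-,\,-1),\qquad\tau>0,\quad(q,p_\pm,t_\pm)\in\hat L_\pm,\quad c=t_+-t_- .
\end{equation}
The momenta $p_\pm$ are bounded, because $\Sigma$ is compact. Lemma \ref{L:limit} gives the first assertion.

Let $\cP$ be the pushforward of $\cH$ to $\R_c$. By \eqref{E:difference}, $\cP$ is locally constant away from $0$, and $\MS(\cP)\subset\{\sigma\le0\}$. Hence $\cP$ vanishes on $c<0$. The sign of $\sigma$ means that $(\Gamma_{[0,\infty)}\cP)_0=0$. It follows that $\cP_0=0$, and that the costalk of $\cP$ at $0$ is isomorphic to $\cP_c$ for any $c>0$. This costalk is $\Hom(\cF_+,\cG)$. Also $\colim\cP_c=\Gamma(Q;\cE(\cG))$, since $Q$ is compact. This gives the first isomorphism.

For the second, use Sato's triangle on $M=Q\times\R$ \cite[\S\S4.3--4.4]{KS}:
\[
\Delta^*\sHom(\pr_1^*\cF_+,\pr_2^*\cG)\longrightarrow\sHom(\cF_+,\cG)\longrightarrow\dot\pi_*\muhom(\cF_+,\cG),
\]
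where $\dot\pi:S^*M\to M$ is the projection. The embedding $(x,c)\mapsto(x,T_{-c}x)$ is non-characteristic for $\sHom(\pr_1^*\cF_+,\pr_2^*\cG)$, so it pulls this sheaf back to $\cH$. The first term of the triangle is thus $\cH|_{c=0}$, whose sections are $\cP_0=0$.

Choose $q_0$ to be a regular value of both projections $L_\pm\to Q$, such that the sheets of $\hat L_+$ over $q_0$ have distinct heights, and likewise those of $\hat L_-$. This is possible because distinct sheets have distinct slopes. For $c$ outside a discrete set, the fronts of $\hat L_+$ and $T_c\hat L_-$ are disjoint graphs near $q_0\times[-C,C+c]$. Then $\sHom$ commutes with restriction to the line $q_0\times\R$. Hence $\cE(\cG)_{q_0}=\Hom_\infty(\cX,\cX')$, where $\cX$ and $\cX'$ are the restrictions of $\cF_+$ and $\cG$ to that line. We must show that composition
\begin{equation}\label{E:compose}
\Hom_\infty(\cX,\one)\otimes\Hom_\infty(\one,\cX')\longrightarrow\Hom_\infty(\cX,\cX')
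\end{equation}
is an isomorphism. We do so for any $\cX'$ with microsupport in $\{\tau\ge0\}$ that vanishes for large $t$.

The sheaf $\cX$ has jumps of rank one at a discrete set of heights $a_1<a_2<\cdots$. Forgetting the jumps after $a_j$ gives a map $\cX\to\cX_j$. Here $\cX_j$ is a finite extension of the sheaves $K_{[a_i,\infty)}$, and the fibre of the map is supported in $[a_{j+1},\infty)$. For fixed $c$ and large $j$, this fibre has no maps to $T_c\cX'$ or $T_c\one$. So both sides of \eqref{E:compose} are the colimits of their values on the $\cX_j$, and we may assume $\cX=K_{[a,\infty)}$.

Now $\Gamma(\R;\cX')=\Gamma(\R;\one)=0$ by the microlocal Morse lemma. The triangle $T_a\one\to K_\R\to K_{[a,\infty)}$ therefore reduces the claim to $\cX=T_a\one$, where it is immediate.

Finally, $V(\cG)$ is the colimit of the stalks of $\cX'$ as $t\to-\infty$. So the natural map $\cE(\cF_-)\otimes\cM\to\cE(\cF_-\otimes\cM)$ is an isomorphism at $q_0$. Both sides are local systems, so it is an isomorphism.
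\end{proof}

\begin{lemma}\label{L:limit}
Let $M$ be a Riemannian manifold, let $X\subset T^*M$ be a closed cone containing the zero section, and let $\cX$ be a sheaf on $M\times\R_c$ with $\MS(\cX)\subset\{\sigma\le0\}$. Suppose there is a constant $R$ such that, for large $c$,
\[
\MS(\cX)\subset\{\xi\in X\}\cup\{|\xi|\le R|\sigma|\}.
\]
Then the slices $\cX^c$ form a direct system, and its colimit $\cX^\infty$ has microsupport in $X$. There is a natural map $\cX\to\pr^*\cX^\infty$, which restricts on each slice to the canonical map.
\end{lemma}

\begin{proof}
Since $\sigma\le0$, the restriction $\Gamma(O\times(a,\infty);\cX)\to\Gamma(O\times(a,b);\cX)$ is an isomorphism for all open $O$ and all $a<b$ \cite[\S5.2]{KS}. This gives the direct system and the natural map. It also identifies $\cX^\infty$ with $i^*j_*\cX$, where $j$ and $i$ are the inclusions of $M\times\R$ and $M\times\{\infty\}$ in $M\times(-\infty,\infty]$.

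Use the coordinate $y=1/c$, with dual coordinate $\eta$, so that $|\sigma|=y^2|\eta|$. By \cite[Theorem 6.3.1 and Corollary 6.4.4]{KS}, each covector in $\MS(i^*j_*\cX)$ is a limit of covectors $\xi_k$, where $(\xi_k;y_k,\eta_k)\in\MS(\cX)$, $y_k\to0$ and $y_k\eta_k\to0$. For each large $k$, either $\xi_k\in X$ or $|\xi_k|\le Ry_k^2|\eta_k|$. The last quantity tends to zero, so the limit lies in $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Weinstein}]
Take $\lambda=i_Y\omega$, $H=F-F(x_0)$ and $Z=\{x_0\}$. The level $H^{-1}(0)$ is compact, and on it $\lambda(X_H)=dF(Y)$ is positive away from $x_0$. So Theorem \ref{T:Homoclinic} applies.
\end{proof}

\section{The Legendrian case}\label{S:Legendrian}

A Legendrian has no whisker to cap it off, so the action along its Reeb flow is unbounded in both directions. We therefore work with sheaves on a cover of $Q$ itself. A contact form on $S^*Q$ corresponds to a positive homogeneous Hamiltonian $H$. In this section $\Lambda_a$ denotes the image of $\Lambda$ under its flow, and $T_a$ is the functor given by (I). Movies for this flow satisfy $\sigma\le0$ and $|\xi|\le R|\sigma|$ on any cover, so Lemma \ref{L:limit} applies to them.

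\begin{proof}[Proof of Theorem \ref{T:Chords}]
Suppose that $\Lambda$ has no chord, so that the $\Lambda_a$ are pairwise disjoint. After applying a small contactomorphism to $\Lambda$ and to the contact form, we may assume that $\Lambda$ is real analytic. Let $\tilde Q$ be the universal cover and put $Q'=\tilde Q/\Pi$. The Legendrian lifts to $S^*Q'$, and we keep the name $\Lambda$ for a lift.

By Lemma \ref{L:wrapped} below, there is a simple sheaf $\cF$ on $Q'$ with $\MS(\cF)=\Lambda$ and $\colim_aT_a\cF=0$. By the same lemma, $\cF$ cannot have both compact support and perfect stalks.

\smallskip
\textit{Cases (b) and (c).} Here $Q'$ is connected and non-compact. Any two stalks of $\cF$ differ by finitely many extensions by microstalks. If the support were compact, all stalks would therefore be perfect. So the support of $\cF$ is not compact.

The antipodal Legendrian $-\Lambda$ has no chord for the Hamiltonian $H(-\xi)$, whose flow takes it to $-\Lambda_{-a}$ in time $a$. Write $T'_a$ for the corresponding functors. In the same way we obtain a sheaf $\cG$ with non-compact support, $\MS(\cG)=-\Lambda$ and $\colim_aT'_a\cG=0$.

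Let $\tilde\cF$ and $\tilde\cG$ be the pullbacks to $\tilde Q$ of $T_1\cF$ and $T'_1\cG$. We claim that for every deck transformation $\delta$,
\begin{equation}\label{E:vanish}
\Gamma_c(\tilde Q;\tilde\cF)=\Gamma_c(\tilde Q;\delta\tilde\cG)=\Gamma_c(\tilde Q;\tilde\cF\otimes\delta\tilde\cG)=0 .
\end{equation}
Let $\varpi:Q'\to Q$ be the covering and consider
\[
P_a=\Gamma\bigl(Q;\ \varpi_!T_a\cF\otimes\varpi_!T'_a\cG\otimes K[\pi_1Q]\bigr).
\]
These are the stalks of the pushforward to $\R$ of a tensor product of movies on $Q\times\R$. For $a>0$ we have $\Lambda_a\cap\Lambda_{-a}=\emptyset$, so the tensor product has no covector with $\xi=0$ and $\sigma\ne0$ there. The pushforward is thus locally constant on $a>0$, and $P_1\cong\colim P_a=0$. The last term in \eqref{E:vanish} is a direct summand of $P_1$. The other two vanish by the same argument with one factor omitted.

Next we find an element $\delta$ and a decomposition $\tilde Q=O^-\sqcup W\sqcup O^+$, homeomorphic to that of $\R^n$ by a hyperplane $W$, with the following property:
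\begin{equation}\label{E:separate}
\tilde\cF|_{W\cup O^+}\ \text{ and }\ \delta\tilde\cG|_{W\cup O^-}\ \text{ are nonzero local systems.}
\end{equation}

In case (b), identify $\tilde Q$ with $\R^n$, and take a closed ball $B$ containing the fronts of both sheaves. Outside $B$ they are nonzero local systems. Let $B'$ be a larger concentric ball, and choose $\delta$ with $\delta B'\cap B=\emptyset$. A homeomorphism supported in $\delta B'$ shrinks $\delta B$ to a set so small that a hyperplane separates it from $B$. Let $W$ be the preimage of this hyperplane.

In case (c), compactify $\tilde Q$ to a closed ball, and let $\Omega\subset\partial\tilde Q$ be the complement of the limit set of $\Pi$. Quasiconvexity implies that $(\tilde Q\cup\Omega)/\Pi$ is compact \cite{Bowditch}. The fronts of the two sheaves are $\Pi$-cocompact, so they accumulate only on the limit set. Their supports are not $\Pi$-cocompact, so each accumulates at a point of $\Omega$. Hence there are non-empty open sets $\Omega_1,\Omega_2\subset\Omega$ near which $\tilde\cF$ and $\tilde\cG$, respectively, are nonzero local systems.

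Pairs of fixed points of deck transformations are dense in $\partial\tilde Q\times\partial\tilde Q$. Choose $\delta_0$ with attracting point in $\Omega_1$ and repelling point in $\Omega_2$. Let $O^+$ be a small cap of the ball around the attracting point. If $\delta$ is a high power of $\delta_0$, then $\delta^{-1}(W\cup O^-)$ lies close to the repelling point. This gives \eqref{E:separate}.

The local systems in \eqref{E:separate} are constant, since closed half-spaces are contractible. Call their stalks $V$ and $V'$. A closed half-space has no compactly supported cohomology, so the first two equalities in \eqref{E:vanish} give
\[
\Gamma_c(O^-;\tilde\cF)=\Gamma_c(O^+;\delta\tilde\cG)=0 .
\]
On $O^-$ the tensor product $\tilde\cF\otimes\delta\tilde\cG$ is $\tilde\cF\otimes V'$, and on $O^+$ it is $V\otimes\delta\tilde\cG$. Neither half contributes to its compactly supported sections. Therefore
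\[
0=\Gamma_c(\tilde Q;\tilde\cF\otimes\delta\tilde\cG)\cong\Gamma_c(W;V\otimes V')\cong V\otimes V'\neq0,
\]
which is absurd.

\smallskip
\textit{Case (a).} Now $Q'$ is closed and simply connected. We apply Lemma \ref{L:wrapped} with different coefficients, which we first construct.

Let $m\ge2$ be the least positive degree with $H_m(Q';\Q)\neq0$. By Poincar\'e duality, $m\neq n-1$. Put $X=\Omega^\infty\Sigma^\infty S^m$. By the rational Hurewicz theorem, and since stable cohomotopy agrees rationally with cohomology, there are maps
\[
S^m\longrightarrow Q'\xrightarrow{\ g\ }X
\]
whose composite has degree $d\ne0$. The group $\pi_{n-1}(X)$ is finite. Replacing $g$ by a multiple, we may assume that its pullback to the sphere $\Lambda$ is null-homotopic.

There are a field $k$ and a reduced class $\theta\in\tilde H_*(\Omega^2S^m;k)$ whose image $\theta'$ in the Pontryagin ring $H_*(\Omega^2X;k)$ is not nilpotent. For $m$ even, take $k=\Q$ and the reduced class of a generator of $\pi_{m-2}$. The target ring is then a polynomial or Laurent polynomial ring, and $\theta'\ne0$. For $m$ odd, take $k=\F_p$ with $p$ an odd prime not dividing $d$. The ring $H_*(\Omega^2S^m;\F_p)$ contains a polynomial algebra, and it injects into $H_*(\Omega^2X;\F_p)$ under stabilization \cite{CLM}. A self-map of $S^m$ of degree $d$ induces an automorphism of this ring. So we may take for $\theta$ a polynomial generator.

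Replace $K$ by the nonzero $E_\infty$-algebra
\[
K=C_*(\Omega^2X;k)[\theta'^{-1}].
\]
The infinite loop map $\Omega^2X\to GL_1(K)$ deloops to a map $X\to B^2GL_1(K)$. Composing it with $g$ gives a gerbe on $Q'$, and we use sheaves of $K$-modules twisted by this gerbe.

Every twisted local system is zero. Indeed, let $V$ be the stalk of one. Because $V$ extends over $S^m$, the map $\Omega^2S^m\to GL_1(K)\to\operatorname{Aut}(V)$ is null-homotopic. So $\theta'$ acts on $V$ as zero. It also acts invertibly, and hence $V=0$.

We check that the tools used in Lemma \ref{L:wrapped} remain available. Twisted sheaves are locally ordinary sheaves. So microsupport estimates and Lemma \ref{L:limit} are unchanged, as is the doubling in (II), which is $K$-linear and glued from local cones. For short times, the kernel in \cite{GKS} and its inverse are supported near the diagonal, where the two pullbacks of the gerbe are canonically identified. They therefore act on twisted sheaves, which gives (I).

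It remains to find a simple twisted microsheaf along $\Lambda$, where the gerbe is trivial. Over $k$, the obstructions are the Maslov class and the relative second Stiefel--Whitney class \cite[Part 10]{Guillermou}. They vanish for $n\ge4$ because $H^1(\Lambda)=H^2(\Lambda)=0$. They vanish for $n=3$ because $S^2$ is simply connected and both $S^2$ and $Q'$ are spin. Extending scalars to $K$ gives the microsheaf.

Lemma \ref{L:wrapped} thus gives a simple twisted sheaf $\cF$. Its support is compact, so it suffices to show that its stalks are perfect. On the category of twisted sheaves with microsupport in $\Lambda$, the stalk and microstalk functors preserve limits and colimits. This is a local statement, proved in \cite[\S4]{GPS}, and it implies that these functors are corepresented by compact objects.

A sheaf whose microstalks vanish is a local system, and hence is zero. So the corepresentatives of the microstalks generate the category. Every compact object is then a retract of a finite extension of their shifts. This applies to the corepresentatives of the stalks. Since the microstalks of $\cF$ are perfect, so are its stalks. This contradicts Lemma \ref{L:wrapped}.
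\end{proof}

\begin{lemma}\label{L:wrapped}
Let $Q'$ be a cover of $Q$, and let $\Lambda\subset S^*Q'$ be a closed connected analytic Legendrian with no chord for the lifted Reeb flow. With either choice of coefficients above, there is a simple sheaf $\cF$ with $\MS(\cF)=\Lambda$ and $\colim_aT_a\cF=0$. No such sheaf has both compact support and perfect stalks.
\end{lemma}

\begin{proof}
By (II), there is a sheaf $\cS$ that is simple along $\Lambda$ and has $\MS(\cS)\subset\Lambda\cup\Lambda_\epsilon$. Let $u:\R\to[\epsilon,\infty)$ be smooth and non-decreasing, with $u(a)=\epsilon$ for $a\le0$ and $u(a)=a$ for large $a$. As there are no chords, $\Lambda\cup\Lambda_{u(a)}$ is a Legendrian isotopy. It is generated by Hamiltonians that vanish near $\Lambda$ and equal $u'(a)H$ near $\Lambda_{u(a)}$. Let $\cX$ be the resulting movie of $\cS$. By Lemma \ref{L:limit}, its colimit $\cF_0$ has microsupport in $\Lambda$.

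To see that $\cF_0$ is simple, note that $\pr_*\cX=\cS$, because $\sigma\le0$ on $\MS(\cX)$. The counit $\pr^*\cS\to\cX$ is an isomorphism over $a<0$. By involutivity \cite[\S6.5]{KS}, the microsupport of its cone meets the connected Legendrian $\Lambda\times\R$ in an open and closed subset. That subset is therefore empty. Lemma \ref{L:limit}, applied to this cone, shows that the cone of $\cS\to\cF_0$ has microsupport in $\Lambda_\epsilon$. So $\cF_0$ agrees microlocally with $\cS$ along $\Lambda$.

Now take the movie $\cX_0$ of $\cF_0$ under the Reeb flow itself. By Lemma \ref{L:limit}, $\cX_0^\infty$ is a local system. The fibre of $\cX_0\to\pr^*\cX_0^\infty$ has the same microsupport as $\cX_0$, and its colimit is zero. Its slice at $a=0$ is the required sheaf $\cF$.

Suppose that $\cF$ has compact support and perfect stalks. It is then constructible, with dual $\cF^\vee=\sHom(\cF,K)$. For $a>0$ the microsupports of $\cF$ and $T_a\cF$ are disjoint, so by \cite[Proposition 5.4.14]{KS},
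\[
\Hom(\cF,T_a\cF)\cong\Gamma(Q';\cF^\vee\otimes T_a\cF).
\]
In the twisted case, the twists of the two factors cancel. By the same disjointness, the transition maps on the right are isomorphisms for $a>0$. The right side commutes with colimits, so it vanishes.

Finally, take $\sHom$ from $\pr^*\cF$ to the movie of $\cF$, and let $\cP$ be its pushforward to $\R$. We have just shown that $\cP$ vanishes on $a>0$, and $\MS(\cP)\subset\{\sigma\le0\}$. As in the proof of Lemma \ref{L:pairing}, the costalk of $\cP$ at $0$ then vanishes. Up to a shift this costalk is $\Hom(\cF,\cF)$. Hence $\cF=0$, which is impossible for a simple sheaf.
\end{proof}

\end{document}
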